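# Lipschitz-free spaces determine dimension and type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free spaces $\mathcal F(\mathbb R^n)$ ($n\ge1$), $\mathcal F(\ell_p)$ ($1\le p<\infty$) and $\mathcal F(c_0)$ are pairwise non-isomorphic. For $n>m$, the space $\mathcal F(\mathbb R^n)$ does not even embed bi-Lipschitzly into $\mathcal F(\mathbb R^m)$. A linear embedding of $\mathcal F(X)$ into $\mathcal F(Y)$ transfers type, superreflexivity and UMD from $Y$ to $X$. The space $\mathcal F(\ell_1)$ is weakly sequentially complete. Our main tool, an integral representation of operators from $L_1$ into free spaces, also detects $n$-dimensional Hausdorff measure and classifies the spaces $C^k([0,1]^n)$ up to isomorphism.

## 1. Results

Scalars are real. The Lipschitz-free space $\mathcal F(M)$ of a pointed metric space is the closed span of the point evaluations $\delta(x)$ in $\mathrm{Lip}_0(M)^*$. Unless qualified, "embeds" means "is linearly isomorphic to a subspace".

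A basic question is how much of $M$ is determined by the isomorphism class of $\mathcal F(M)$. Aliaga and Pernecká [AP] characterized the functionals on $\mathrm{Lip}_0(M)$ that are represented by measures. We represent operators $L_1\to\mathcal F(M)$ by measures acting on derivatives, and read the geometry of $M$ from the representing kernel.

### Dimension

Naor and Schechtman [NS], building on Kislyakov [Kis], proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L_1$. Whether $\mathcal F(\mathbb R^n)$ and $\mathcal F(\mathbb R^m)$ are isomorphic has remained open for every pair $n>m\ge2$; see [Ma, Problem 1].

Let $\mathcal P(K)$ denote the probability measures on a compact metric space $K$, with the Wasserstein-1 (earth mover) metric. It is isometric to a subset of $\mathcal F(K)$.

**Theorem A.** *Let $n>m\ge1$ and let $K\subset\mathbb R^n$ be compact with positive measure. Then $\mathcal P(K)$ admits no bi-Lipschitz embedding into $\mathcal F(\mathbb R^m)$. In particular, $\mathcal F(\mathbb R^n)$ does not embed into $\mathcal F(\mathbb R^m)$, either linearly or bi-Lipschitzly.*

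### Infinite-dimensional Banach spaces

Different Banach spaces can have isomorphic free spaces: $\mathcal F(c_0)\simeq\mathcal F(C[0,1])$ [DF]. Three distinguishing results are known.

- $\mathcal F(X)$ detects the bounded approximation property of $X$ [GK].
- $\mathcal F(X)$ is weakly sequentially complete if $X$ is superreflexive [KP, ANPP].
- For infinite-dimensional $X$, $\mathcal F(X)\simeq\mathcal F(\ell_2)$ implies $X\simeq\ell_2$ (Cúth and Kalenda [CK]).

For a finite scalar matrix $U$, let $\|U\|_{r,X}$ be its norm as an operator between finite $\ell_r$-sums of $X$.

**Theorem B.** *Let $X,Y$ be Banach spaces such that $\mathcal F(X)$ embeds into $\mathcal F(Y)$. For each $1<r<\infty$ there is $\kappa<\infty$ such that*
$$\|U\|_{r,X}\le\kappa\,\|U\|_{r,Y}\quad\text{for every finite scalar matrix }U.$$
*Consequently each of the following properties passes from $Y$ to $X$: type $p$; type $p$ of the dual; superreflexivity; UMD; being isomorphic to a Hilbert space.*

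Theorem B cannot separate $\ell_1$ from $c_0$. The next theorem does, answering a question that goes back to [DF, CDW].

**Theorem C.** *$\mathcal F(\ell_1)$ is weakly sequentially complete. In particular, it does not contain $c_0$.*

**Corollary.** *The spaces $\mathcal F(\mathbb R^n)$ ($n\ge1$), $\mathcal F(\ell_p)$ ($1\le p<\infty$) and $\mathcal F(c_0)$ are pairwise non-isomorphic.*

### Metric spaces and smooth functions

For complete $M$, the space $\mathcal F(\mathbb R)$ embeds into $\mathcal F(M)$ exactly when $M$ is not purely 1-unrectifiable [AGPP]. Kania and Kąkol [KK] proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R\times\mathbb Z^k)$. We obtain a result in every dimension.

**Theorem D.** *Let $M$ be a complete metric space. Suppose that $\mathcal F(K)$ embeds into $\mathcal F(M)$ for some compact $K\subset\mathbb R^n$ of positive measure. Then $\mathcal H^n(M)>0$. If $\mathcal H^n$ is also $\sigma$-finite on $M$, then $M$ contains a bi-Lipschitz copy of a compact subset of $\mathbb R^n$ of positive measure.*

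Thus, among complete spaces of $\sigma$-finite $\mathcal H^n$-measure, the isomorphism class of $\mathcal F(M)$ determines whether $M$ is purely $n$-unrectifiable.

Let $I=[0,1]$. It is classical that $C^k(I)\simeq C(I)$. Henkin [He] and Kislyakov [Kis] showed that for $k\ge1$ and $n\ge2$ the space $C^k(I^n)$ is not isomorphic to $C(I)$, nor to a quotient of it. We know of no previous result distinguishing two of these latter spaces.

**Theorem E.** *For $k,l,n,m\ge1$, the spaces $C^k(I^n)$ and $C^l(I^m)$ are isomorphic if and only if $n=m=1$ or $(k,n)=(l,m)$.*

We do not decide whether the dual spaces $\mathrm{Lip}_0(\mathbb R^2)$ and $\mathrm{Lip}_0(\mathbb R^3)$ are isomorphic.

**Sources of the methods.** Lemma 2 is in the spirit of Kalton's representation of operators on $L_1$ [Ka]. Lemma 3 is a div–curl argument in the sense of Murat and Tartar [Mu]. Section 6 uses a change of density of Nikishin–Maurey type. Section 7 combines Bourgain's cutoff construction [Bo], also used in [KP], with a gliding hump in the coordinates.

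## 2. Preliminaries

For $\xi\in\mathcal F(M)$ and any Lipschitz $f$, we write $\langle\xi,f\rangle$ for $\langle\xi,f-f(0)\rangle$. We use three known facts.

**(F1)** If $0\in N\subset M$, then $\mathcal F(N)$ is isometrically the subspace of $\mathcal F(M)$ annihilated by the functions vanishing on $N$. Every separable subspace of $\mathcal F(M)$ lies in $\mathcal F(N)$ for some closed separable $N$.

**(F2)** For separable $M$, a functional on $\mathrm{Lip}_0(M)$ belongs to $\mathcal F(M)$ if and only if it tends to zero along every bounded, pointwise null sequence. This follows from the Krein–Šmulian theorem.

**(F3)** [ANPP] Let $M$ be complete. If $W\subset\mathcal F(M)$ is weakly compact and $\varepsilon>0$, there is a compact $L\subset M$ such that every element of $W$ is within $\varepsilon$ of an element of $\mathcal F(L)$. Moreover, $\mathcal F(M)$ is weakly sequentially complete if $\mathcal F(L)$ is so for every compact $L\subset M$.

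Throughout, $K\subset\mathbb R^n$ is compact, $0\in K$ and $|K|>0$. For $h\in L_1(\mathbb R^n;\mathbb R^n)$ put
$$\langle qh,f\rangle=\int h\cdot\nabla f\,dx .$$
For smooth compactly supported $h$, integration by parts and (F2) give $qh\in\mathcal F(\mathbb R^n)$. By density this holds for all $h$. The operator $q$ is onto, because its adjoint $f\mapsto\nabla f$ is bounded below.

A Lipschitz function vanishing on $K$ has zero gradient a.e. on $K$. So by (F1), $q$ maps $L_1(K;\mathbb R^n)$ into $\mathcal F(K)$.

Whenever a nonzero $\theta\in\mathbb R^n$ is fixed, we write
$$s_j(x)=\cos(j\,\theta\cdot x).$$

**Lemma 1.**

(a) *If $v\cdot\theta=0$ and $\psi\in L_1(K)$, then $\|q(\psi s_jv)\|\to0$.*

(b) *For $w\in\mathbb R^n$, the sequence $q(1_Ks_jw)$ is weakly null, and its pairing with $j^{-1}\sin(j\theta\cdot x)$ tends to $\frac12|K|\,\theta\cdot w$.*

*Proof.* For $\psi\in C_c^\infty(\mathbb R^n)$ we have $\langle q(\psi s_jv),f\rangle=-\int s_jf\,\partial_v\psi\,dx$, since $\partial_vs_j=0$. As $f$ ranges over the unit ball of $\mathrm{Lip}_0(\mathbb R^n)$, the functions $f\,\partial_v\psi$ form a relatively compact subset of $L_1$. The integrals therefore tend to zero uniformly, by the Riemann–Lebesgue lemma. Density of $C_c^\infty$ in $L_1$ gives (a). Part (b) is again the Riemann–Lebesgue lemma. ∎

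We omit the factor $1_K$ from now on.

## 3. Representation and localization

Consider the following data:

- a compact metrizable space $\Omega$ and a dense subalgebra $\mathcal A\subset C(\Omega)$ containing the constants;
- a countable family of linear maps $\partial_\alpha:\mathcal A\to C(\Omega)$, $\alpha\in J$, such that for each $u$ only finitely many $\partial_\alpha u$ are nonzero;
- a compact convex symmetric set $B\subset[-1,1]^J$, which is the whole cube unless stated otherwise.

Define the seminorm
$$[u]=\max_{y\in\Omega,\ z\in B}\ \sum_\alpha z_\alpha\,\partial_\alpha u(y).$$
Let $\mathcal A^*$ be the Banach space of linear functionals that are bounded for this seminorm.

**Lemma 2.** *Let $Q:L_1(K;\mathbb R^d)\to\mathcal A^*$ be a bounded operator, and put $Q_i\psi=Q(\psi e_i)$. There are a finite positive measure $\sigma$ on $K\times\Omega$, with absolutely continuous first marginal, and Borel functions $a_{i\alpha}$ and $0\le\rho_i\le1$, such that*
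$$(a_{i\alpha})_{\alpha\in J}\in\rho_iB,\qquad \int\rho_i\,d\sigma\le\|Q_i\|\,|K|,$$
*and, for all $h\in C(K;\mathbb R^d)$ and $u\in\mathcal A$,*
$$\langle Qh,u\rangle=\int h(x)\cdot Du(x,y)\,d\sigma,\qquad\text{where }\ D_iu(x,y)=\sum_\alpha a_{i\alpha}(x,y)\,\partial_\alpha u(y).$$

*Proof.* For finitely many $\psi_r\in L_1(K)$ and $u_r\in\mathcal A$ we have
$$\Big|\sum_r\langle Q_i\psi_r,u_r\rangle\Big|\le\|Q_i\|\int_K\Big[\sum_r\psi_r(x)u_r\Big]dx .$$
This is clear for indicators of disjoint sets. It follows for simple functions by rewriting the sum, and in general by density.

On $C(K\times\Omega\times B)$ consider the seminorm $p(G)=\|Q_i\|\int_K\max_{y,z}|G(x,y,z)|\,dx$. For continuous $\psi_r$, the right side above equals $p(G)$ for
$$G(x,y,z)=\sum_r\psi_r(x)\sum_\alpha z_\alpha\partial_\alpha u_r(y).$$
The Hahn–Banach and Riesz theorems give a signed measure $\omega_i$ on $K\times\Omega\times B$ such that $|\int G\,d\omega_i|\le p(G)$ for all continuous $G$, and
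$$\langle Q_i\psi,u\rangle=\int\psi(x)\sum_\alpha z_\alpha\partial_\alpha u(y)\,d\omega_i .$$
The domination by $p$ implies that the marginal of $|\omega_i|$ on $K$ is at most $\|Q_i\|\,dx$.

Let $\sigma_i$ be the marginal of $|\omega_i|$ on $K\times\Omega$. Put $\sigma=\sum_i\sigma_i$ and $\rho_i=d\sigma_i/d\sigma$. Let $a_{i\alpha}$ be the density, with respect to $\sigma$, of the marginal of $z_\alpha\omega_i$. For each finitely supported rational $(t_\alpha)$ we have $\sum t_\alpha a_{i\alpha}\le\rho_i\max_{z\in B}\sum t_\alpha z_\alpha$ a.e. Hence $(a_{i\alpha})_\alpha\in\rho_iB$ outside a null set, on which we set $a_{i\alpha}=0$. ∎

Note that $|D_iu|\le[u]$. Let $R(x,y)\subset\mathbb R^d$ be the span of the columns $(a_{i\alpha}(x,y))_{i\le d}$, $\alpha\in J$. By Gram–Schmidt, the orthogonal projection onto $R$ is a Borel function of $(x,y)$.

Given nonzero $\theta\in\mathbb R^n$ and $\eta\in\mathbb R^d$, consider the condition
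$$\|Q(\psi s_jv)\|\to0\quad\text{for all }\psi\in C(K)\text{ and all }v\perp\eta. \tag{1}$$
Call a sequence $(u_j)$ in $\mathcal A$, indexed by an infinite set of positive integers, *admissible* if for every $\phi\in\mathcal A$:

- $\sup_j[\phi u_j]<\infty$, and
- the functions $D(\phi u_j)-\phi Du_j$ form a relatively compact subset of $L_1(\sigma;\mathbb R^d)$.

**Lemma 3.** *Assume (1), and let $(u_j)$ be admissible. Then $s_jDu_j$ has weak\* convergent subsequences in $L_\infty(\sigma;\mathbb R^d)$. The limit of any such subsequence has the form $\beta\eta$, where the scalar function $\beta$ vanishes a.e. on $\{\eta\notin R\}$. Along that subsequence,*
$$\langle Q(s_jw),\phi u_j\rangle\to(w\cdot\eta)\int\phi\beta\,d\sigma\qquad(w\in\mathbb R^d,\ \phi\in\mathcal A). \tag{2}$$

*Proof.* The sequence is bounded and $L_1(\sigma)$ is separable, so convergent subsequences exist. Let $b$ be the limit of one. For $\psi\in C(K)$,
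$$\langle Q(\psi s_jw),\phi u_j\rangle=\int\psi\phi\,w\cdot s_jDu_j\,d\sigma+\int s_j\psi\,w\cdot\big(D(\phi u_j)-\phi Du_j\big)\,d\sigma .$$
The first marginal of $\sigma$ is absolutely continuous, so $s_j\to0$ weak\* in $L_\infty(\sigma)$. By compactness the last integral tends to zero. Thus the left side tends to $\int\psi\phi\,w\cdot b\,d\sigma$.

If $w\perp\eta$, this limit is zero by (1). The products $\psi(x)\phi(y)$ span a dense subspace of $C(K\times\Omega)$, so $w\cdot b=0$ a.e. Hence $b=\beta\eta$, and taking $\psi=1$ gives (2). Finally, each $s_jDu_j$ takes its values in $R$, and so does its weak\* limit. ∎

## 4. Proof of Theorem A

Take $\Omega=\mathbb R^m\cup\{\infty\}$ and $\mathcal A=\mathbb R+C_c^\infty(\mathbb R^m)$, with the $m$ partial derivatives.

**Proposition 4.** *If $n>m$, then $\mathcal F(K)$ does not embed into $\mathcal A^*$.*

*Proof.* Let $T$ be an embedding, and apply Lemma 2 to $Q=Tq$. Fix $\theta\in S^{n-1}$. By Lemma 1(a), condition (1) holds with $\eta=\theta$. By Lemma 1(b), and since $T$ is bounded below, there are $u_j\in\mathcal A$ with
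$$[u_j]\le1,\qquad u_j(0)=0,\qquad\liminf_j\langle Q(s_j\theta),u_j\rangle>0 .$$
We have $D(\phi u_j)-\phi Du_j=u_jD\phi$, and $\nabla\phi$ has compact support. So $(u_j)$ is admissible by the Arzelà–Ascoli theorem. By (2), $\int\beta\,d\sigma>0$. Therefore
$$\sigma\{(x,y):\theta\in R(x,y)\}>0\qquad\text{for every }\theta\in S^{n-1}.$$
But $\sigma$ and $R$ do not depend on $\theta$, and $\dim R\le m<n$. Each $R(x,y)$ thus meets $S^{n-1}$ in a null set. Integrating over $\theta$ contradicts Fubini's theorem. ∎

Give $\mathbb R^m$ the maximum norm, so that $[u]$ is the Lipschitz constant of $u$. By truncation and mollification, every 1-Lipschitz function is a pointwise limit of 1-Lipschitz functions in $\mathcal A$. Hence $\mathcal F(\mathbb R^m)\subset\mathcal A^*$ isometrically. This proves the linear statement of Theorem A.

For the nonlinear statement we use weak\* differentiation, as in [HM]. The precise result is [AK, Theorem 3.5]: a Lipschitz map $\Psi$ from a cube in $\mathbb R^p$ into the dual of a separable space has, at a.e. $t$, a linear weak\* derivative satisfying
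$$\|\Psi'(t)r\|=\lim_{h\to0}\frac{\|\Psi(t+hr)-\Psi(t)\|}{|h|}\qquad(r\in\mathbb R^p).$$

Suppose that $\Phi:\mathcal P(K)\to\mathcal A^*$ is a bi-Lipschitz embedding. Choose distinct points $x_i$ dense in $K\setminus\{0\}$ and put $\xi_i=2^{-i}\delta(x_i)$. For $t\in[0,1]^{\mathbb N}$, the element $\sum t_i\xi_i$ is a probability measure once the missing mass is placed at $0$. Put $\Psi(t)=\Phi(\sum t_i\xi_i)$.

The space $\mathcal A^*$ is the dual of a separable space. By Fubini's theorem there is a point $t$ at which the differentiation theorem holds in the first $p$ variables, for every $p$. Then $\sum r_i\xi_i\mapsto\Psi'(t)r$ is linear, and bounded above and below, on a dense subspace of $\mathcal F(K)$. This contradicts Proposition 4. ∎

## 5. General targets

In Sections 5–8, $\Omega=(\mathbb R/4\mathbb Z)^{\mathbb N}$, the algebra $\mathcal A$ consists of the smooth functions of finitely many coordinates, and the $\partial_\alpha$ are the partial derivatives. We also regard elements of $\mathcal A$ as periodic functions on $\mathbb R^{\mathbb N}$. Such a function is 1-Lipschitz on $\ell_\infty$ exactly when $\sum_\alpha|\partial_\alpha u|\le1$. It is 1-Lipschitz on $\ell_1$ exactly when $\max_\alpha|\partial_\alpha u|\le1$. A compact subset of the unit ball of either space is identified with its homeomorphic image in $\Omega$.

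**Lemma 5.** *Let $Z$ be $\ell_1$ or $\ell_\infty$, let $L$ be a compact subset of its unit ball, and let $g:L\to[-\gamma,\gamma]$ be 1-Lipschitz. Then $g$ is a uniform limit on $L$ of functions $u\in\mathcal A$ that satisfy $|u|\le\gamma$ and are 1-Lipschitz on $Z$.*

*Proof.* Put $d_p(y,z)=\|(\operatorname{dist}(y_\alpha-z_\alpha,4\mathbb Z))_{\alpha\le p}\|_Z$. On $L\times L$ these pseudometrics increase to $\|y-z\|$, and the convergence is uniform by Dini's theorem. Hence $\min_{z\in L}(g(z)+d_p(\cdot,z))\to g$ uniformly on $L$. Truncate these functions at $\pm\gamma$ and mollify them on $(\mathbb R/4\mathbb Z)^p$. ∎

We now fix the setting for Theorems B and D. Let $E=(\mathbb R^n,\|\cdot\|)$ be a normed space, and give $K\subset E$ the induced metric. Let $M\subset\ell_\infty$ be closed and separable, with $0\in M$. Let $T:\mathcal F(K)\to\mathcal F(M)$ satisfy
$$\|\xi\|\le\|T\xi\|\le C\|\xi\| .$$

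The set $W=\{Tqh:\|h(x)\|\le1\text{ a.e.}\}$ is weakly compact. Let $L\ni0$ be the compact set given by (F3) for $\varepsilon=|K|/16$. Dilations of $M$ induce isometries of free spaces, so we may assume that $L$ lies in the unit ball.

Choose $B$ to contain every vector $(y-y')/\|y-y'\|$ with $y\ne y'$ in $M$. Then $[u]$ dominates the Lipschitz constant of $u$ on $M$, so restriction is a contraction $\mathcal F(M)\to\mathcal A^*$. Given vectors $v_1,\dots,v_d$ spanning $E$, apply Lemma 2 to
$$Qh=Tq\Big(\sum_ih_iv_i\Big).$$
In particular, $\int\rho_i\,d\sigma\le C|K|\,\|v_i\|$.

**Proposition 6.** *For each $\theta\in E^*$ of norm one there are $\beta\in L_\infty(\sigma)$ and $u_j\in\mathcal A$ with $\sum_\alpha|\partial_\alpha u_j|\le1$ such that, along a subsequence,*
$$s_jD_iu_j\to\beta\,\theta(v_i)\ \text{ weak* for all }i,\qquad\text{and}\qquad\int_{K\times L}\beta\,d\sigma\ge|K|/8 .$$

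*Proof.* By Lemma 1(a), condition (1) holds with $\eta=(\theta(v_i))_i$. Choose $w\in E$ with $\|w\|=\theta(w)=1$, and put $\xi_j=Tq(s_jw)\in W$. By Lemma 1(b), $(\xi_j)$ is weakly null and $\liminf\|\xi_j\|\ge|K|/2$.

Take 1-Lipschitz functions $f_j\in\mathrm{Lip}_0(M)$ norming $\xi_j$. Along a subsequence, $f_j\to f$ pointwise. The functions $g_j=(f_j-f)/2$ are 1-Lipschitz and tend to zero uniformly on $L$. Since $(\xi_j)$ is weakly null, $\liminf\langle\xi_j,g_j\rangle\ge|K|/4$.

Choose $\xi_j'\in\mathcal F(L)$ with $\|\xi_j-\xi_j'\|\le\varepsilon$. Lemma 5, applied to $g_j$, gives $u_j\in\mathcal A$ with
$$\sum_\alpha|\partial_\alpha u_j|\le1,\qquad\|u_j\|_\infty\to0,\qquad\liminf_j\langle\xi_j',u_j\rangle\ge|K|/4-\varepsilon .$$
This sequence is admissible, because $u_jD\phi\to0$ uniformly. Let $\beta$ be given by Lemma 3.

If $\phi\in\mathcal A$ satisfies $0\le\phi\le1$ and $\phi=1$ on $L$, then $\limsup[\phi u_j]\le1$. By (2),
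$$\int\phi\beta\,d\sigma=\lim_j\langle\xi_j,\phi u_j\rangle\ge|K|/4-2\varepsilon=|K|/8 .$$
Let $\phi$ tend pointwise to $1_L$ along a sequence of such functions. ∎

## 6. Proof of Theorem B

**Lemma 7.** *Suppose that $\mathcal F(X)$ embeds into $\mathcal F(Y)$. There is a constant $\Lambda$ with the following property. Let $v_1,\dots,v_d\in X$ span a subspace $E$, and let $(\theta_k)$ be finitely many unit vectors in $E^*$. Then on some finite measure space there are functions $\rho_i,\beta_k\ge0$ with*
$$\int\rho_i\le\Lambda\|v_i\|,\qquad\int\beta_k=1,$$
*such that at almost every point:*

(∗) *the matrix $(\beta_k\theta_k(v_i))_{k,i}$ is a limit of matrices $(y_k^*(y_i))_{k,i}$, where $y_k^*\in Y^*$, $y_i\in Y$, $\|y_k^*\|\le1$ and $\|y_i\|\le\rho_i$.*

*Proof.* Normalize the embedding $T$ as in Section 5. Identify $E$ with $\mathbb R^n$ and take $K=[0,1]^n$. By (F1), $T$ maps $\mathcal F(K)$ into $\mathcal F(M)$ for some closed separable linear subspace $M\subset Y$. Embed $M$ linearly and isometrically in $\ell_\infty$. Let $B$ be the closure of its unit ball in $[-1,1]^{\mathbb N}$. Apply Proposition 6 to each $\theta_k$ to obtain $\beta_k$.

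Each function $s_jDu_j$ takes its values in the closed convex set
$$\Gamma(x,y)=\overline{\Big\{\Big(\sum_\alpha t_\alpha a_{i\alpha}(x,y)\Big)_{i\le d}:\ t\text{ finitely supported},\ \|t\|_1\le1\Big\}} .$$
Testing against the support function of $\Gamma$ at rational vectors shows that the weak\* limit $(\beta_k\theta_k(v_i))_i$ also lies in $\Gamma$ a.e.

Each such $t$ defines a functional of norm at most one on $M$, which extends to $Y$. Each row $(a_{i\alpha})_\alpha\in\rho_iB$ is a coordinatewise limit of vectors in $M$ of norm at most $\rho_i$. This proves (∗).

Property (∗) is preserved when $\beta_k$ is multiplied by a function of modulus at most one. So we may assume that $\beta_k\ge0$ and $\int\beta_k\,d\sigma=1/8$. Replace $\sigma$ by $8\sigma$ and take $\Lambda=8C$. ∎

We use Pisier's theorem that a Banach space has no type $t>1$ if and only if it contains almost isometric copies of every $\ell_1^d$; see [Pi]. Below, $(\epsilon_i)$ are independent random signs.

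**Step 1: the case of trivial type.** Suppose that $Y$ has no type $t>1$. Let $|U|$ be the matrix of absolute values of the entries of $U$. Testing $U$ on disjointly supported vectors of $\ell_1^d$ gives
$$\|U\|_{r,Y}\ge\big\||U|\big\|_{r,\mathbb R}\ge\|U\|_{r,X}.$$
So assume from now on that $Y$ has type $t>1$, with constant $\tau_Y$.

**Step 2: $X$ has nontrivial type.** Suppose not. Then for every $d$ there are unit vectors $v_1,\dots,v_d\in X$ and unit functionals $\theta_\epsilon$ on their span, $\epsilon\in\{\pm1\}^d$, with $\epsilon_i\theta_\epsilon(v_i)\ge1/2$.

Apply Lemma 7 and put $\bar\rho=d^{-1}\sum_i\rho_i$. At each point, the set $G=\{i:\rho_i\le2\bar\rho\}$ has at least $d/2$ elements. By (∗) and the type inequality in $Y$,
$$\frac d4\,\mathbb E_\epsilon\beta_\epsilon\le\mathbb E_\epsilon\sum_{i\in G}\epsilon_i\beta_\epsilon\theta_\epsilon(v_i)\le2\tau_Y\,d^{1/t}\bar\rho .$$
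Integration gives $d/4\le2\tau_Y\Lambda d^{1/t}$, which is false for large $d$. So $X$ has some type $s>1$, with constant $\tau_X$.

**Step 3: a common majorant.** Let $r'$ be the conjugate exponent of $r$. The norm $\|U\|_{r,X}$ is the supremum of the sums
$$S=\sum_{k,i}U_{ki}\lambda_k\theta_k(v_i),$$
where $\sum\|v_i\|^r=1$, $\lambda_k\ge0$, $\sum\lambda_k^{r'}=1$, and the $\theta_k$ are unit functionals on $E=\operatorname{span}(v_i)$. Fix such a sum. Apply Lemma 7 to the $\theta_k$ and to the list consisting of the $v_i$ together with a finite $\frac12$-net of the unit sphere of $E$. Below, the index $i$ runs over the original vectors only.

We claim that for any indices $k_0,\dots,k_N$, with repetitions allowed,
$$\int\max_{0\le p\le N}\beta_{k_p}\le H:=2\Lambda\tau_X(N+1)^{1/s}. \tag{3}$$
Partition the measure space into sets $G_p$ on which $\beta_{k_p}$ attains the maximum, and put $c_p=\int_{G_p}\beta_{k_p}$. By (∗), if $v$ is in the net and $\rho$ is its associated function, then $\beta_k|\theta_k(v)|\le\rho$ for all $k$. So the seminorm $\sum_pc_p|\theta_{k_p}(v)|$ is at most $\Lambda$ on the net. It is therefore at most $2\Lambda\|v\|$ on all of $E$.

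Apply this to $v=\sum_p\epsilon_px_p$, where $\|x_p\|=\theta_{k_p}(x_p)=1$, and average over the signs. Since $\mathbb E|\theta_{k_p}(v)|\ge1$, we get $\sum_pc_p\le H$. This is (3).

Fix $N\ge1$ so large that $2H/(N+1)\le4^{-r'}$. This choice does not depend on $U$ or on the vectors. Let $k_0,\dots,k_N$ be independent random indices with distribution $(\lambda_k^{r'})$, and put
$$w=\mathbb E\max_{1\le p\le N}\beta_{k_p}.$$
Then $\int w\le H$. By Jensen's inequality and the symmetry between the indices,
$$\sum_k\lambda_k^{r'}\int(\beta_k-w)^+\le\mathbb E\int\Big(\beta_{k_0}-\max_{p\ge1}\beta_{k_p}\Big)^+\le\frac1{N+1}\,\mathbb E\int\max_{p\ge0}\beta_{k_p}\le\frac H{N+1}.$$

Call $k$ *good* if $\int\min(\beta_k,w)\ge1/2$. The other indices satisfy $\sum\lambda_k^{r'}\le4^{-r'}$, so they contribute at most $\frac14\|U\|_{r,X}$ to $S$. Put $\gamma_k=\min(\beta_k,w)/\int\min(\beta_k,w)$ for good $k$, and $\gamma_k=0$ otherwise. Then $\gamma_k\le2\beta_k$ and $\gamma_k\le2w$, and
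$$S\le\tfrac14\|U\|_{r,X}+\int\sum_{k,i}U_{ki}\lambda_k\gamma_k\theta_k(v_i). \tag{4}$$

**Step 4: absorption.** Fix $A>0$. At each point put $G=\{i:\rho_i\le Aw\|v_i\|\}$.

By (∗) and $\gamma_k\le2\beta_k$, the terms of the integrand in (4) with $i\in G$ sum to at most $2Aw\|U\|_{r,Y}$. Since $\gamma_k\le2w$, the remaining terms sum to at most
$$2w\,\|U\|_{r,X}\Big(\sum_{i\notin G}\|v_i\|^r\Big)^{1/r}.$$
For $v_i\ne0$ we have $\int_{\{i\notin G\}}w\le\Lambda/A$. So Hölder's inequality gives
$$\int w\Big(\sum_{i\notin G}\|v_i\|^r\Big)^{1/r}\le H^{1/r'}(\Lambda/A)^{1/r}.$$
Choose $A$ so that the right side is at most $1/8$. Then
$$S\le\tfrac12\|U\|_{r,X}+2AH\|U\|_{r,Y}.$$
Taking the supremum proves the inequality with $\kappa=4AH$.

**Consequences.** Each listed property is a uniform bound on a family of matrices.

- Type $p>1$ is the uniform boundedness of the matrices $(2^{-d/p}\epsilon_i)_{\epsilon,i}$, with $r=p$.
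- Type $p$ of the dual is covered because $\|U\|_{r,X^*}=\|U^{\mathsf T}\|_{r',X}$.
- If $X$ and $X^*$ have type 2, then $X$ is isomorphic to a Hilbert space, by Kwapień's theorem [Kw].
- UMD is the uniform boundedness of finite dyadic martingale transforms, with $r=2$ [Pi].
- Superreflexivity is equivalent to dyadic martingale type $r$ for some $r>1$ [Pi]. This is the uniform boundedness of the maps $(f_k)\mapsto\sum_k(\mathbb E_k-\mathbb E_{k-1})f_k$ from $\ell_r(L_r(X))$ to $L_r(X)$, over finite dyadic filtrations. ∎

## 7. Proof of Theorem C and the Corollary

By (F3) and dilation, it suffices to treat $\mathcal F(L)$ for a compact subset $L\ni0$ of the unit ball of $\ell_1$. Suppose that $(\xi_k)$ is a weakly Cauchy sequence in the unit ball of $\mathcal F(L)$ whose limit $\xi\in\mathrm{Lip}_0(L)^*$ is not in $\mathcal F(L)$. By (F2) there are $c>0$ and 1-Lipschitz functions $f_j$, tending to zero uniformly on $L$, with $\langle\xi,f_j\rangle>3c$.

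In this section write $|\nabla u|=\max_\alpha|\partial_\alpha u|$. The Hahn–Banach theorem in $C_0(\Omega\times\mathbb N)$ gives positive measures $\mu_k$ on $\Omega$, of mass at most one, with
$$|\langle\xi_k,u\rangle|\le\int|\nabla u|\,d\mu_k\qquad(u\in\mathcal A). \tag{5}$$
Passing to a subsequence, assume that $\mu_k\to\mu$ weak\*.

**Claim.** *For all $n$, $k_0$ and $\gamma>0$ there are $k\ge k_0$ and $u\in\mathcal A$ with*
$$|\nabla u|\le1,\qquad|u|\le\gamma,\qquad\langle\xi_k,u\rangle\ge c,\qquad\int\max_{\alpha\le n}|\partial_\alpha u|\,d\mu\le\gamma .$$

*Proof.* Take $N=2^h$ with $h\ge n/\gamma^2$. Choose $j_1,k_1,\dots,j_N,k_N$ in this order, so large that $|f_{j_i}|\le\gamma$, $k_l\ge k_0$, and
$$\langle\xi_{k_l},f_{j_i}\rangle>3c\quad(i\le l),\qquad|\langle\xi_{k_l},f_{j_i}\rangle|<c\quad(i>l).$$
By Lemma 5, we can replace each $f_{j_i}$ by some $F_i\in\mathcal A$ with $|\nabla F_i|\le1$ and $|F_i|\le\gamma$, keeping these inequalities.

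For a dyadic interval $\Delta\subset\{1,\dots,N\}$ with left half $\Delta^-$ and right half $\Delta^+$, put
$$F_\Delta=\frac1{|\Delta|}\Big(\sum_{i\in\Delta^-}F_i-\sum_{i\in\Delta^+}F_i\Big).$$
Bessel's inequality for the Haar system gives
$$\sum_\Delta\frac{|\Delta|}N\int\sum_{\alpha\le n}|\partial_\alpha F_\Delta|^2\,d\mu\le n .$$
Since $\sum_\Delta|\Delta|/N=h$, the integral is at most $\gamma^2$ for some $\Delta$. Take $u=F_\Delta$ and $k=k_l$, where $l=\max\Delta^-$. Then $\langle\xi_k,u\rangle\ge(3c-c)/2=c$. ∎

Put $\gamma_j=c\,2^{-j-2}$. We choose integers $n_j,k_j$ and functions $u_j,g_j\in\mathcal A$ inductively, with $0\le g_j\le1$ and $\int g_j\,d\mu<\gamma_j$.

At step $j$, put $\phi_j=\prod_{i<j}(1-g_i)$. Choose $n_j>n_{j-1}$ so that all earlier $u_i$ and $g_i$ depend only on the first $n_j$ coordinates. The Claim and the convergence $\mu_k\to\mu$ provide $u_j$ and $k_j$ with
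$$|\nabla u_j|\le1,\qquad|u_j|\,|\nabla\phi_j|\le\gamma_j,\qquad\langle\xi_{k_j},u_j\rangle\ge c,\qquad\int g_i\,d\mu_{k_j}<\gamma_i\quad(i<j),$$
and with $\int\max_{\alpha\le n_j}|\partial_\alpha u_j|\,d\mu<\gamma_j/2$. Choose $g_j$ uniformly within $\gamma_j/2$ of this last integrand.

Let $w_j=\phi_ju_j$. By (5),
$$|\langle\xi_{k_j},u_j-w_j\rangle|\le\int(1-\phi_j)\,d\mu_{k_j}+\gamma_j\le\sum_{i\le j}\gamma_i .$$
Hence $\langle\xi_{k_j},w_j\rangle\ge c/2$.

Now fix a coordinate $\alpha$. There are three cases.

- If $n_{j+1}<\alpha$, then $\partial_\alpha w_j=0$.
- At most one $j$ satisfies $n_j<\alpha\le n_{j+1}$. For it, $|\partial_\alpha w_j|\le1+\gamma_j$.
- If $\alpha\le n_j$, then $|\partial_\alpha w_j|\le\phi_jg_j+2\gamma_j=\phi_j-\phi_{j+1}+2\gamma_j$.

Thus $\sum_j|\partial_\alpha w_j|\le2+c$ for every $\alpha$. So all finite sums $\sum\pm w_j$ are $(2+c)$-Lipschitz on $\ell_1$, and $\zeta\mapsto(\langle\zeta,w_j\rangle)_j$ is a bounded operator $\mathcal F(L)\to\ell_1$.

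By Schur's theorem, this operator maps $(\xi_k)$ to a norm convergent sequence. Therefore $\sup_k|\langle\xi_k,w_j\rangle|\to0$ as $j\to\infty$. This contradicts $\langle\xi_{k_j},w_j\rangle\ge c/2$. ∎

**Proof of the Corollary.** Theorem A separates the spaces $\mathcal F(\mathbb R^n)$ from one another. It also separates each of them from $\mathcal F(X)$ for infinite-dimensional $X$, because that space contains $\mathcal F(\mathbb R^{n+1})$.

The optimal types of $\ell_p$ and of its dual are $\min(p,2)$ and $\min(p',2)$. This pair determines $p$, and by Theorem B it is an isomorphic invariant of the free space. For $c_0$ the pair is $(1,1)$, so only $\ell_1$ and $c_0$ remain to be separated. Theorem C separates them, since $\mathcal F(c_0)$ contains $c_0$ [GK]. ∎

## 8. Proof of Theorem D

Write $\nabla^lu=(\partial^\alpha u)_{|\alpha|=l}$ and $\zeta^{[l]}=(\zeta^\alpha)_{|\alpha|=l}$. Matrices carry the Hilbert–Schmidt norm, and $\nu^s$ is the Lebesgue-singular part of a measure $\nu$.

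**Lemma 8.** *Let $N$ be a matrix and $c>0$, with $|N\zeta^{[l]}|\ge c|\zeta^{[l]}|$ for all $\zeta\in\mathbb R^m$. Let $\nu$ be a finite signed measure and $e$ a finite matrix-valued measure on $\mathbb R^m$ such that*
$$\int N\nabla^lu\,d\nu=\int(de)\,\nabla^lu\qquad(u\in C_c^\infty(\mathbb R^m)).$$

(a) *Then $c\|\nu^s\|\le\|e^s\|$.*

(b) *If $\nu=w\,dy$, then $|\{|w|>t\}|\le C_0\|e\|/t$ for all $t>0$. Here $C_0$ depends only on $c$, a bound for $|N|$, and the dimensions and order.*

*Proof.* (a) The measure $\omega=N\nu-e$ satisfies $\int(d\omega)\nabla^lu=0$ for all test functions $u$. The theorem of De Philippis and Rindler [DR, Theorem 1.1] states that, at $|\omega|^s$-almost every point, $d\omega/d|\omega|$ lies in the wave cone of this equation. That is, it annihilates $\zeta^{[l]}$ for some $\zeta\ne0$.

Write $\nu^s=a\tau$ and $e^s=e'\tau$, where $\tau=|\nu^s|+|e^s|$. At $\tau$-almost every point, $(aN-e')\zeta^{[l]}=0$ for some $\zeta\ne0$. Hence $c|a|\le|e'|$, and we integrate.

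(b) Taking Fourier transforms gives
$$\hat w(\zeta)=\frac{(\hat e(\zeta)\zeta^{[l]})\cdot(N\zeta^{[l]})}{|N\zeta^{[l]}|^2}.$$
The multipliers are smooth away from the origin and homogeneous of degree zero. So they are of weak type $(1,1)$, by the Mikhlin–Hörmander theorem. Apply this to mollifications of $e$ and pass to the limit. ∎

**Proof of Theorem D.** By (F1), we may assume that $M$ is a closed separable subset of $\ell_\infty$. Use Section 5 with the Euclidean norm, $v_i=e_i$, and $B$ the whole cube.

By Proposition 6 and Lemma 3, for every unit vector $\theta$ the set $\{(x,y)\in K\times L:\theta\in R\}$ has positive measure. By Fubini's theorem, $R=\mathbb R^n$ on a subset of $K\times L$ of positive measure. So there are indices $\alpha_1,\dots,\alpha_n$ and a Borel set $S\subset K\times L$ with $\sigma(S)>0$ on which the matrix $A=(a_{i\alpha_k})_{i,k}$ has a bounded inverse.

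Let $\mu$ be the marginal of $\sigma|_S$ on $L$, and let $g(y)=(y_{\alpha_1},\dots,y_{\alpha_n})$. For $u\in\mathcal A$ define $\mathcal Du\in L_\infty(\mu;\mathbb R^n)$ by
$$\int\chi\,\mathcal Du\,d\mu=\int_S\chi(y)\,A^{-1}Du\,d\sigma\qquad(\chi\in L_1(\mu)).$$
This map is bounded for $[\cdot]$ and satisfies the Leibniz rule. If $u$ depends only on the coordinates $\alpha_1,\dots,\alpha_n$, then $\mathcal D_ku=\partial_{\alpha_k}u$.

We claim that $\mathcal Du_j\to0$ weak\* whenever $[u_j]$ is bounded and $u_j\to0$ uniformly on $L$. Compose $u_j$ with a smooth 1-Lipschitz function that is the identity near $u_j(L)$ and has small supremum norm. This does not change $Du_j$ on $K\times L$. So we may assume that $u_j\to0$ uniformly on $\Omega$. For continuous $h$ and $\phi\in\mathcal A$,
$$\int\phi\,h\cdot Du_j\,d\sigma=\langle Tqh,\phi u_j\rangle-\int u_j\,h\cdot D\phi\,d\sigma\to0,$$
because $Tqh\in\mathcal F(M)$. Hence $Du_j\to0$ weak\*, which proves the claim.

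By the claim and Lemma 5, we can define $\mathcal Df$ for every Lipschitz $f$ on $L$. It is the weak\* limit of $\mathcal Du_j$, for any $[\cdot]$-bounded sequence $u_j$ converging to $f$ uniformly on $L$. This extension is bounded and satisfies the Leibniz rule. By a diagonal argument, it is weak\* continuous along bounded, pointwise convergent sequences. In other words, $\mathcal D_1,\dots,\mathcal D_n$ are Weaver derivations. They satisfy $\mathcal D(F\circ g)=(\nabla F)\circ g$ for smooth $F$. In particular, $\mathcal D_ig_k=\delta_{ik}$.

Let $\nu=g_*\mu$. By (F2), the functional $F\mapsto\int\mathcal D_i(F\circ g)\,d\mu$ belongs to $\mathcal F(\mathbb R^n)$. So it equals $qh_i$ for some $h_i\in L_1(\mathbb R^n;\mathbb R^n)$. Thus
$$\int\partial_iF\,d\nu=\int h_i\cdot\nabla F\,dx\qquad(F\in C_c^\infty(\mathbb R^n),\ i\le n).$$
Lemma 8(a), with $l=1$ and $N$ the identity, shows that $\nu$ is absolutely continuous. Since $g$ is Lipschitz, $\mu\ll\mathcal H^n$. As $\mu\ne0$, we get $\mathcal H^n(L)>0$.

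Now suppose that $\mathcal H^n$ is $\sigma$-finite on $M$. Choose a Borel set $L'\subset L$ with $0<\mathcal H^n(L')<\infty$ on which $\mu$ and $\mathcal H^n$ are equivalent. Three known theorems finish the proof.

1. By Schioppa [Sc], a Radon measure on a complete separable metric space has $n$ independent Alberti representations if it carries Weaver derivations with $\mathcal D_ig_k=\delta_{ik}$ for Lipschitz $g_1,\dots,g_n$. This applies to $\mu$, hence to $\mathcal H^n|_{L'}$.
2. By Bate and Weigt [BW, Theorem 1.1], a Borel set of finite $\mathcal H^n$-measure in a complete metric space is $n$-rectifiable if $\mathcal H^n$ restricted to it has $n$ independent Alberti representations.
3. By Kirchheim [Kir], an $n$-rectifiable set of positive $\mathcal H^n$-measure contains a bi-Lipschitz copy of a compact subset of $\mathbb R^n$ of positive measure. ∎

## 9. Proof of Theorem E

Put $d=\binom{n+k-1}k$ and $d'=\binom{m+l-1}l$. We prove the following.

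**Proposition 9.** *If $C^k(I^n)^*$ embeds into $C^l(I^m)^*$, then $d\le d'$. If also $d=d'$, then $n\le m$.*

Applied in both directions, this shows that an isomorphism forces $d=d'$ and $n=m$. For $n\ge2$ the number $d$ is strictly increasing in $k$, so $k=l$. Together with $C^k(I)\simeq C(I)$, this gives Theorem E.

*Proof.* Let $T$ be the embedding. Take $K=I^n$, $\Omega=I^m$ and $\mathcal A=C^l(I^m)$. Let the $\partial_\alpha$ be the $d'$ derivatives of order $l$. Let $\Pi u$ be the Taylor polynomial of $u$ of degree $l-1$ at $0$. For $h\in L_1(K;\mathbb R^d)$ define
$$\langle q_kh,f\rangle=\int_Kh\cdot\nabla^kf\,dx,\qquad\langle Qh,u\rangle=\langle Tq_kh,u-\Pi u\rangle .$$
Lemma 2 gives $Du=A\nabla^lu$, where $A(x,y)$ is a bounded $d\times d'$ matrix.

**Step 1: applying Lemma 3.** Fix $\theta\in S^{n-1}$ and put $\eta=\theta^{[k]}$. If $v\perp\eta$, then the homogeneous polynomial $v\cdot\zeta^{[k]}$ vanishes at $\theta$. Hence $v\cdot\nabla^k=\sum_i\partial_{w_i}P_i$, where $w_i\perp\theta$ and the $P_i$ are constant-coefficient operators of order $k-1$. Lemma 1(a), tested on the functions $P_if$, gives (1).

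Testing on $j^{-k}\cos(j\theta\cdot x-k\pi/2)$ shows that $\liminf\|q_k(s_j\eta)\|>0$. This sequence is weakly null and $\Pi$ has finite rank. So also $\liminf\|Q(s_j\eta)\|>0$.

By the Leibniz rule and the Arzelà–Ascoli theorem, every sequence with $[u_j]\le1$ and $\Pi u_j=0$ is admissible. Choose one that almost norms $Q(s_j\eta)$. Lemma 3 then gives a nonzero $\beta$ that vanishes a.e. on $\{\eta\notin\operatorname{ran}A\}$.

Let $P$ be the orthogonal projection onto $\eta^\perp$. Since Lemma 3 applies to all such sequences, every Borel set $S\subset K\times\Omega$ satisfies
$$\sup_{[u]\le1}\Big|\int_Ss_j\,PA\nabla^lu\,d\sigma\Big|\to0 . \tag{6}$$

**Step 2: $\beta$ vanishes a.e. on the set**
$$G=\{(x,y):PA\zeta^{[l]}\ne0\text{ for all }\zeta\ne0\}.$$

Let $\nu_j^S$ be the marginal of $s_j\sigma|_S$ on $I^m$. It suffices to show that $\|\nu_j^S\|\to0$ for every Borel set $S\subset G$. Indeed, approximating $A$ by simple functions then gives $\int_Ss_jDu_j\,d\sigma\to0$, so that $\int_S\beta\,d\sigma=0$.

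Since $\|\nu_j^S\|\le\sigma(S)$, we may split $S$ into countably many pieces and sum the estimates. So assume that $|PA\zeta^{[l]}|\ge c|\zeta^{[l]}|$ on $S$, for a fixed $c>0$. Given $0<\varepsilon<1$, split $S$ into countably many pieces $S'$ with two properties:

- on $S'$, the matrix $PA$ stays within $\varepsilon$ of one of its values $N$;
- the marginal $\mu'$ of $\sigma|_{S'}$ on $I^m$ is either singular, or has a density with values in $\{0\}\cup[b,2b]$ for some $b>0$.

Fix a piece of positive measure. By (6) and the Hahn–Banach theorem, for large $j$ the measure $\nu=\nu_j^{S'}$ satisfies the hypothesis of Lemma 8 with $\|e\|\le C_1\varepsilon\,\sigma(S')$. Here $C_1$ depends only on the dimensions. Also, $|\nu|\le\mu'$.

In the singular case, Lemma 8(a) gives $\|\nu\|\le C_1\varepsilon\,\sigma(S')/c$. In the other case, $\nu=w\,dy$, where $|w|\le2b$ and $w$ vanishes outside a set of measure at most $\sigma(S')/b$. Lemma 8(b) gives
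$$\|\nu\|\le\sqrt\varepsilon\,\sigma(S')+2b\,\big|\{|w|>\sqrt\varepsilon\,b\}\big|\le(1+2C_0C_1)\sqrt\varepsilon\,\sigma(S').$$
Summing over the pieces and letting $\varepsilon\to0$ shows that $\|\nu_j^S\|\to0$.

**Step 3: counting dimensions.** By Steps 1 and 2, for every $\theta$ the following holds on a set of positive $\sigma$-measure:
$$\theta^{[k]}\in\operatorname{ran}A,\qquad\text{and}\qquad A\zeta^{[l]}\in\mathbb R\,\theta^{[k]}\ \text{ for some }\zeta\in S^{m-1}.$$
By Fubini's theorem, a single matrix $A$ satisfies both conditions for all $\theta$ in a set $\Theta\subset S^{n-1}$ of positive measure. No nonzero homogeneous polynomial vanishes on $\Theta$, so the vectors $\theta^{[k]}$, $\theta\in\Theta$, span $\mathbb R^d$. Hence $A$ is onto and $d\le d'$.

If $d=d'$, then $A$ is invertible. So $\zeta\mapsto\mathbb R\,A\zeta^{[l]}$ is a smooth map from $S^{m-1}$ into projective space. Its image contains the image of $\Theta$ under the immersion $\theta\mapsto\mathbb R\,\theta^{[k]}$. Comparing Hausdorff dimensions gives $n\le m$. ∎
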